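\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\La}{\mathcal{L}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ein}{E_{\mathrm{in}}}
\newcommand{\Eout}{E_{\mathrm{out}}}
\DeclareMathOperator{\tra}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ball}{Ball}

\begin{document}
\title{Spanning Tree Preconditioners and Optimal Ultrasparsifiers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An ultrasparsifier of an $n$-vertex weighted graph is a reweighted subgraph with $n-1+k$ edges that approximates the graph spectrally. We show that, for every $0\le k\le n$, the best relative condition number that can be guaranteed is
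$$\Theta\left(\min\left\{n,\ \frac nk\log\frac{2n}{k}\right\}\right).$$
The upper bound is achieved in deterministic polynomial time for arbitrary weights. It improves the bounds of Kolla, Makarychev, Saberi and Teng and of Jambulapati and Sidford, also when these are combined with optimal low-stretch trees.

Our main tool is a variational method for choosing a tree. It shows that every connected weighted graph with $m$ edges has a spanning tree with relative condition number at most $m$. This is sharp, and it proves the conjecture of Goreinov, Tyrtyshnikov and Zamarashkin for the subspaces that arise from weighted graphs.

As a second application, we show that if the approximating graph need not be a subgraph, then the optimal condition number is $\Theta(n/(k+1))$.
\end{abstract}

\section{Introduction}

A spectral sparsifier replaces a graph by a sparser one with a similar Laplacian. Batson, Spielman and Srivastava~\cite{BSS} showed that $O(n)$ edges suffice to approximate any $n$-vertex graph within a constant factor. Recursive solvers for Laplacian systems call for still sparser graphs, which are only a few edges away from a tree. Following Spielman and Teng~\cite{ST04}, a reweighted subgraph $U$ of $G$ is a \emph{$(\kappa,k)$-ultrasparsifier} if it has at most $n-1+k$ edges and
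\begin{equation}\label{eq:ultra}
\La_U\preceq \La_G\preceq \kappa\,\La_U .
\end{equation}
The basic question is how small $\kappa$ can be made for given $n$ and $k$.

Spielman and Teng obtained $\kappa=\frac nk\log^{O(1)}n$. Kolla, Makarychev, Saberi and Teng~\cite{KMST} improved this to $\frac nk\log n\,\tilde O(\log\log n)$ by adding a sparsified patch to a low-stretch spanning tree~\cite{AKPW,EEST,ABN08}. Their bound is $n/k$ times the average stretch of the tree. It therefore improves with the trees of Abraham and Neiman~\cite{AN}, and it becomes $O(\frac nk\log n)$ with the optimal trees recently constructed by Hajiaghayi~\cite{Haj}. Jambulapati and Sidford~\cite{JS} showed that one can do better when $k$ is large. They obtained $O((n/k)^2)$ in general. For polynomially bounded weights they also obtained $(n/k)^{1+o(1)}$ when $n/k=\omega(\log^\delta n)$ for a constant $\delta>0$, and a further bound when $n/k$ is a power of $\log\log n$.

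In this paper, we answer the question up to a constant factor. For every $0\le k\le n$, the optimal value of $\kappa$ is
$$\Theta\left(\min\left\{n,\ \frac nk\log\frac{2n}{k}\right\}\right),$$
where the minimum is read as $n$ when $k=0$ (Theorems~\ref{thm:upper} and~\ref{thm:lower}). In particular, $\epsilon n$ extra edges give $\kappa=\Theta(\epsilon^{-1}\log(2/\epsilon))$ with no dependence on $n$. At the other end, a tree alone gives $\kappa=O(n)$, and in the worst case the first $\log n$ extra edges gain only a constant factor. A lower bound of order $\frac nk\log n$ is stated in~\cite[Theorem~4.5]{KMST}. It cannot hold for all $k$, as~\cite{BSS,JS} already show. By our results, it is the right order precisely when $\Omega(\log n)\le k\le n^{1-\Omega(1)}$. Our lower bound has an independent proof.

Our main technical result concerns trees. Boman and Hendrickson~\cite{BH} observed that the condition number of a spanning tree is at most its total stretch. With~\cite{Haj}, this gives $O(m\log n)$ for a graph with $m$ edges, and no bound based on total stretch can do better. We prove that some spanning tree $T$, with its original weights, satisfies $\La_G\preceq m\,\La_T$ (Theorem~\ref{thm:forest}).

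This is a case of a conjecture of Goreinov, Tyrtyshnikov and Zamarashkin~\cite{GTZ}: every real $m\times d$ matrix with orthonormal columns has a $d\times d$ submatrix whose inverse has norm at most $\sqrt m$. Sengupta and Pautov~\cite{SP} proved the conjecture for $d=2$. Our theorem proves it whenever the column space is that of a weighted incidence matrix. This class contains the extremal examples of Nesterenko~\cite{Nes}, which are weighted series-parallel graphs in which every spanning tree has condition number exactly $m$.

At a high level, we find the tree by routing a flow so as to minimize an electrical energy plus a penalty that is concave between consecutive integers. At a minimum, the first-order conditions force the edges with fractional flow to connect the graph, and the second-order condition is the spectral inequality that we want. The idea of comparing a Gram matrix with the concavity of a penalty is familiar from sparse regression; see Zhang~\cite{Zhang}.

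To build an ultrasparsifier, we choose $O(k)$ terminals and cut the rest of the graph into pieces with $O(n/k)$ edges each. The pieces are cones in the sense of Elkin, Emek, Spielman and Teng~\cite{EEST}, cut out by region growing~\cite{LR}, and their radii are proportional to their distance from the terminals. (Hajiaghayi~\cite{Haj} similarly uses the distance to a path as a local scale.) We use our trees inside the pieces and the subgraph sparsification of~\cite{KMST} between them. The factor $\log(n/k)$ is paid only once, for the edges between pieces.

As another application, we consider~\eqref{eq:ultra} when $U$ may be any weighted graph on the same vertices. Here the logarithm disappears, and the optimal value is $\Theta(n/(k+1))$ (Theorem~\ref{thm:free}). This result and the sharp constant in Theorem~\ref{thm:forest} are existence statements. Our algorithms for ultrasparsifiers and for trees with condition number $O(m)$ run in polynomial time; we do not obtain nearly linear time.

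\section{Preliminaries}

\textbf{Graph Notation and Definitions.} The input $G=(V,E,w)$ is a connected graph with $n\ge2$ vertices, $m$ edges and positive weights. Parallel edges are allowed. For a weighted graph $H$ and $x\in\R^V$, we write
$$H(x)=x^T\La_Hx=\sum_{e=uv}w_e\,(x(u)-x(v))^2,$$
and $H\preceq H'$ means $\La_H\preceq\La_{H'}$. A set of edges of $G$ is regarded as a graph on $V$ with the original weights. We orient the edges arbitrarily and let $b_e=\one_u-\one_v$ for an edge $e$ from $u$ to $v$. The matrix $B$ has rows $b_e^T$, and $\La^\dagger$ is the pseudoinverse of $\La$.

The \emph{length} of $e$ is $\ell_e=1/w_e$. Distances and (closed) balls refer to these lengths. The \emph{radius} of a graph from $s$ is the largest distance from $s$. By Cauchy--Schwarz, a path $P$ of length $\ell(P)$ from $u$ to $v$ satisfies
\begin{equation}\label{eq:path}
(x(u)-x(v))^2\le \ell(P)\cdot P(x).
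\end{equation}
We let $\deg(v)$ be the number of edges at $v$, and $\vol(X)=\sum_{v\in X}\deg(v)$. For a vector $q\in\R^V$, we write $q(X)=\sum_{v\in X}q(v)$.

\paragraph{Sparsifiers.} We use two known theorems. Both come with deterministic polynomial-time algorithms.

\begin{theorem}[\cite{BSS}]\label{thm:bss}
Every weighted graph $H$ on $n$ vertices has a reweighted subgraph $H'$ with $O(n)$ edges such that $H'\preceq H\preceq 2H'$.
\end{theorem}

\begin{theorem}[\cite{KMST,CNW}]\label{thm:patch}
Let $F$ and $W$ be weighted graphs on $V$ with $\tra(\La_W\La_{F+W}^\dagger)\le t$, where $t\ge1$. Then $W$ has a reweighted subgraph $\tilde W$ with $O(t)$ edges such that $\frac12(F+W)\preceq F+\tilde W\preceq\frac32(F+W)$.
\end{theorem}

With other constants, Theorem~\ref{thm:patch} follows from Claim~3.2 of~\cite{KMST}. The form above comes from Cohen, Nelson and Woodruff~\cite{CNW}: if $\|A\|\le1$ and $\|A\|_F^2\le t$, then $\|A^TS^2A-A^TA\|\le\frac12$ for some diagonal $S$ with $O(t)$ nonzero entries. One applies this to the matrix with rows $\sqrt{w_e}\,b_e^T(\La_{F+W}^\dagger)^{1/2}$, $e\in W$.

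\section{Spanning Trees and Forests}\label{sec:trees}

In this section, we prove two theorems about trees. The first has the best possible constant.

\begin{theorem}\label{thm:forest}
For every integer $1\le k<n$, the graph $G$ has a spanning forest $F$ with at most $k$ components such that every nonzero eigenvalue of $\La_F\La_G^\dagger$ is at least $k/m$. In particular, $G$ has a spanning tree $T$ with $T\preceq G\preceq m\cdot T$.
\end{theorem}

The unweighted cycle shows that $k/m$ is optimal for every $k$. For comparison, the restricted invertibility theorem for general vectors~\cite{SS} gives a bound of order $k^2/(mn)$. The second theorem is algorithmic, and it also controls the radius of the tree.

\begin{theorem}\label{thm:rooted}
Suppose $G$ has radius $D$ from a vertex $s$. In deterministic polynomial time, one can find a spanning tree $T$ that has radius at most $3D$ from $s$ and satisfies $G\preceq C_0m\cdot T$, where $C_0$ is an absolute constant.
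\end{theorem}

\noindent\textbf{Proof Overview.}
We split a vector of demands between two flows $y$ and $z$. The flow $z$ pays its electrical energy. The flow $y$ pays a periodic penalty with curvature $-\alpha$ between integers. Let $F$ be the set of edges on which the optimal $y$ is not an integer. The energy must be curved enough to offset the penalty on $F$, and this gives the eigenvalue bound $\alpha$. The penalty has slope at most $\alpha/2$, so $z$ is small and $y$ carries some demand out of every vertex. The flow $y$ is integral between components of $F$, so each component holds at least one unit of demand. Hence there are few components.

Sections~\ref{sec:potential} and~\ref{sec:forestproof} carry out this argument, and they also prove that the tree in Theorem~\ref{thm:rooted} exists. Sections~\ref{sec:search} and~\ref{sec:rootedproof} are needed only for the running time. There we replace minimization by local search, which is fast when the lengths lie in a polynomial range, and then reduce the general case to this one.

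\subsection{A Periodic Potential}\label{sec:potential}

Let $\{t\}$ denote the fractional part of $t$, and let $\phi(t)=\frac12\{t\}(1-\{t\})$. The function $\phi$ is even, $1$-periodic and $\frac12$-Lipschitz. For $t\notin\Z$, we have $\phi'(t)=\frac12-\{t\}$ and $\phi''(t)=-1$. Given $\alpha>0$ and $d\in\R^V$ with $d(V)=0$, define
$$\Psi(y)=\frac12\,(d-B^Ty)^T\La_G^\dagger(d-B^Ty)+\alpha\sum_{e\in E}\ell_e\,\phi(y_e),\qquad y\in\R^E.$$

\begin{lemma}\label{lem:potential}
The function $\Psi$ has a minimizer $y$. Let $x=\La_G^\dagger(d-B^Ty)$, $z_e=w_eb_e^Tx$ and $F=\{e:y_e\notin\Z\}$. Then:
\begin{enumerate}
\item $B^Ty=d-B^Tz$;
\item $|z_e|\le\alpha/2$ for every $e$, and $z_e=\alpha(\frac12-\{y_e\})$ for $e\in F$;
\item $F$ is a forest, and every nonzero eigenvalue of $\La_F\La_G^\dagger$ is at least $\alpha$;
\item $(B^Ty)(C)$ is an integer for every component $C$ of $(V,F)$.
\end{enumerate}
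\end{lemma}

\begin{proof}
Adding an integer circulation to $y$ does not change $\Psi$. We may therefore restrict $y$ to lie in $[0,1]$ on the edges outside a fixed spanning tree. Under this restriction, a bound on $B^Ty$ implies a bound on $y$. So the sublevel sets of $\Psi$ are compact, and a minimizer exists.

Item 1 holds because $B^Tz=\La_Gx$. Replacing $y$ by $y+\xi$ changes the first term of $\Psi$ by
$$-\sum_e\ell_ez_e\xi_e+\frac12\,\xi^TB\La_G^\dagger B^T\xi .$$
Varying one coordinate at a time gives item 2. If $\xi$ is small and supported on $F$, then $\Psi(y+\xi)$ is a quadratic function of $\xi$. Its Hessian must be positive semidefinite, so
$$\xi^TB\La_G^\dagger B^T\xi\ \ge\ \alpha\sum_{e\in F}\ell_e\xi_e^2\qquad\text{for all $\xi$ supported on $F$.}$$
Equivalently, $AA^T\succeq\alpha I$, where $A$ has rows $\sqrt{w_e}\,b_e^T(\La_G^\dagger)^{1/2}$, $e\in F$. These rows are thus independent, so $F$ is a forest. The matrices $AA^T$, $A^TA$ and $\La_F\La_G^\dagger$ have the same nonzero eigenvalues, which proves item 3. Finally, $(B^Ty)(C)$ is a signed sum of the values $y_e$ on the edges leaving $C$, and these values are integers.
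\end{proof}

\subsection{Proof of Theorem~\ref{thm:forest}}\label{sec:forestproof}

Fix a vertex $s$ and a number $0<\alpha<k/m$. Apply Lemma~\ref{lem:potential} with $d=\frac{k}{2m}\deg-k\one_s$, and let
$$q=B^Ty+k\one_s=\frac{k}{2m}\deg-B^Tz .$$
By item 2, $q(v)\ge\frac12(\frac km-\alpha)\deg(v)>0$ for every $v$. By item 4, $q(C)$ is an integer for every component $C$ of $F$, and hence $q(C)\ge1$. Since $q(V)=k$, there are at most $k$ components. Item 3 gives the eigenvalue bound $\alpha$. As $G$ has finitely many forests, one of them works for $\alpha$ arbitrarily close to $k/m$. For $k=1$, the forest is a spanning tree, and the eigenvalue bound says that $T\succeq G/m$. \qed

\medskip
A different choice of demands preserves the distances from $s$.

\begin{cor}\label{cor:rooted}
For every vertex $s$, there is a spanning tree $T$ with $G\preceq 12m\cdot T$ and $\dist_T(s,v)\le2\dist_G(s,v)$ for all $v$.
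\end{cor}

\begin{proof}
Take $\alpha=1/(12m)$ and $d(v)=\alpha\deg(v)$ for $v\ne s$, with $d(s)$ chosen so that $d(V)=0$. By items 1 and 2, every nonempty $C\subseteq V\setminus\{s\}$ satisfies
$0<(B^Ty)(C)\le\frac32\alpha\vol(C)\le\frac14$.
By item 4, $F$ is then a spanning tree $T$, and item 3 gives $G\preceq12m\cdot T$.

Since $\phi$ is even, we may assume that the edges of $T$ point towards $s$. If $C$ is the subtree below $f\in T$, then $y_f\equiv(B^Ty)(C)$ modulo $1$. Hence $\{y_f\}\le\frac14$ and $z_f\ge\alpha/4$. Summing $b_e^Tx=\ell_ez_e$ along the tree path and along a shortest path gives
$\frac\alpha4\dist_T(s,v)\le x(v)-x(s)\le\frac\alpha2\dist_G(s,v)$.
\end{proof}

\subsection{Local Search}\label{sec:search}

Suppose $V$ is partitioned into at least two clusters, each spanned by a given tree of $G$. Let $F_0$ be the union of these trees and $E'$ the set of edges between different clusters. Let $\Delta(v)$ be the diameter of the tree containing $v$, and $\Delta=\max_v\Delta(v)$. For $e=uv\in E'$, put
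$$a_e=\ell_e+\Delta(u)+\Delta(v),\qquad \mu_e=w_ea_e\ge1,\qquad\text{and let}\quad M=\sum_{e\in E'}\mu_e .$$

\begin{lemma}\label{lem:search}
Given $s$, one can find a spanning tree $T\supseteq F_0$ such that $E'\preceq64M\cdot T$ and $\dist_T(s,v)\le2\dist_G(s,v)+4n\Delta$ for all $v$. The running time is polynomial in the input size, $M$ and $a_{\max}/\ell_{\min}$, where the maximum and minimum are over $E'$.
\end{lemma}

\begin{proof}
Put $a_f=0$ for $f\in F_0$. A \emph{state} consists of a spanning tree $T\supseteq F_0$, rooted at $s$, and a vector $z\in\R^{E'}$ with $|z_e|\le3\mu_e$. Each $e\in E'$ places a supply of $4\mu_e-z_e$ at its tail and $4\mu_e+z_e$ at its head. Each supply is at least $1$, and their total is $8M$. Let $y$ be the flow that routes all supplies to $s$ in $T$. Thus $0\le y_f\le8M$, and $y_f\ge1$ for $f\in T\cap E'$. Define
$$\Phi(T,z)=\frac12\sum_{e\in E'}\ell_ez_e^2+\sum_{f}\Bigl(a_f|y_f|-\frac{\ell_fy_f^2}{64M}\Bigr),\qquad
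x(v)=\sum_{f\in T[v,s]}\Bigl(a_f-\frac{\ell_fy_f}{32M}\Bigr),$$
where $T[v,s]$ is the tree path from $v$ to $s$. So $x(v)$ is the marginal cost of supply at $v$.

A tree path $P$ that uses an edge of $E'$ has $\ell(P)\le\sum_{f\in P}a_f$, because the numbers $a_f$ include the diameters of all clusters that $P$ visits. Also $y_f/(32M)\le\frac14$. Consequently,
\begin{equation}\label{eq:mono}
x(v)-x(u)\ge\tfrac34\dist_T(u,v)\quad\text{if $T[v,s]$ meets the cluster of $u$ and $v$ is outside that cluster.}
\end{equation}
Start from any $T$ and $z=0$, and repeatedly make the first applicable move below.

\emph{(a) Some $e\in E'$ has ends $u,v$ with $x(u)-x(v)>\frac32a_e$.}
Then $e\notin T$. By~\eqref{eq:mono}, $T[v,s]$ avoids the cluster of $u$. Hence $T[u,s]$ contains an edge of $E'$, and if $g$ is the first such edge, then $T-g+e$ is a spanning tree. Replace $T$ by this tree. The new flow arises by pushing $y_g$ units along $e$ from $u$ to $v$ and back to $u$ through $T$. No flow on $E'$ changes sign during the push, since the edges from $g$ up to $s$ carry at least $y_g$. So $\Phi$ is concave along the push, with initial slope $a_e+x(v)-x(u)<-a_e/2$. It drops by at least $a_e/2$.

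\emph{(b) Some $e\in E'$ has $|z_e|>2\mu_e$.}
We have $\partial\Phi/\partial z_e=\ell_ez_e-b_e^Tx$. As (a) does not apply, this derivative has the sign of $z_e$ and absolute value at least $a_e/2\ge\ell_e/2$. The second derivative is at most $\ell_e$. Moving $z_e$ by $\frac12$ towards zero lowers $\Phi$ by at least $\ell_e/8$.

\emph{(c) Some $\xi\in\R^{E'}$ has $\sum_{f\in T}\ell_f\eta_f^2>64M\sum_{e\in E'}\ell_e\xi_e^2$, where $\eta$ is the change in $y$ caused by adding $\xi$ to $z$.}
Scale $\xi$ so that $\|\xi\|_\infty=1$. As (b) does not apply, both $z+\xi$ and $z-\xi$ give states. The average of the two changes in $\Phi$ is less than $-\frac12\sum_e\ell_e\xi_e^2\le-\ell_{\min}/2$. Move to the better state.

Every state has $|\Phi|=O(nMa_{\max})$, so there are $O(nMa_{\max}/\ell_{\min})$ moves. In (c) we test whether a matrix that depends only on $T$ is positive semidefinite. Gaussian elimination does this and returns a witness $\xi$ of polynomial size, so all numbers keep polynomial size.

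Consider the final state. Given $\varphi\in\R^V$, take $\xi_e=w_eb_e^T\varphi$. With tree edges pointing towards $s$, we have $\sum_f\eta_fb_f=-\sum_e\xi_eb_e$. Since (c) does not apply,
$$E'(\varphi)=\sum_{e\in E'}\xi_e\,b_e^T\varphi=-\sum_{f\in T}\eta_f\,b_f^T\varphi\le\Bigl(\sum_{f\in T}\ell_f\eta_f^2\Bigr)^{1/2}T(\varphi)^{1/2}\le\bigl(64M\,E'(\varphi)\,T(\varphi)\bigr)^{1/2}.$$
Thus $E'\preceq64M\cdot T$. Since (a) does not apply, $x$ changes by at most $\frac32\ell_e+3\Delta$ across $e\in E'$. Within a cluster it changes by at most $\Delta/4$. Hence $x(v)\le\frac32\dist_G(s,v)+3n\Delta$. The distance bound follows from~\eqref{eq:mono} with $u=s$, and it is trivial for $v$ in the cluster of $s$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rooted}}\label{sec:rootedproof}

Let $N$ be an upper bound on $n$ and $m$. We obtain the clusters by ball growing. Letting their radii vary by a factor of $O(N)$ avoids the usual logarithmic loss.

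\begin{lemma}\label{lem:balls}
Let $R>0$, and call an edge \emph{short} if $\ell_e\le R/(2N^2)$. Suppose $m'\ge1$ edges are not short. In polynomial time, one can partition $V$ into clusters with centers so that the following holds, where $\rho(v)$ is the radius, from its center, of the subgraph induced by the cluster of $v$. We have $\rho(v)\le2R$ for all $v$, the set $E'$ of edges between clusters has no short edge, and
$$\sum_{e=uv\in E'}w_e\,(\rho(u)+\rho(v))\le32m'.$$
\end{lemma}

\begin{proof}
Let $\nu(X)$ be the number of ends of non-short edges that lie in $X$. We remove clusters one at a time. Balls are taken in the remaining graph, with short edges given length zero, so no short edge is ever cut. Let $I$ be the least integer with $2^I>N$, and let $R_i=R/2^i$. We work in rounds $i=0,\dots,I$. Throughout round $i$, every ball of radius $R_i$ will have $\nu\le2N/2^i$. This is clear for $i=0$.

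Round $i$ continues as long as some vertex $c$ has $\nu(\Ball(c,R_i/2))>N/2^i$, so the property holds in the next round. For such a $c$, let $\beta(\tau)$ be the weight of the remaining edges that leave $\Ball(c,\tau)$. An edge $e$ does so only for $\tau$ in an interval of length at most $\ell_e$. Hence
$$\int_{R_i/2}^{R_i}\beta(\tau)\,d\tau\le\nu(\Ball(c,R_i))\le2\,\nu(\Ball(c,R_i/2)).$$
Choose $\tau\in[R_i/2,R_i]$ with $R_i\,\beta(\tau)\le4\nu(\Ball(c,\tau))$, and remove this ball as a cluster with center $c$. Its true radius is at most $R_i+R/(2N)\le2R_i$.

A vertex that survives round $I$ meets only short edges. As $G$ is connected and $m'\ge1$, no vertex survives. Charge each $uv\in E'$ to the earlier of its two clusters. If that cluster was removed in round $i$, then $\rho(u)+\rho(v)\le4R_i$. The total charge is at most $16\nu(V)=32m'$.
\end{proof}

We now describe the recursive algorithm, keeping $N$ fixed. A single vertex is returned as it is. Otherwise, discard all edges longer than $D$, which does not change distances from $s$. Apply Lemma~\ref{lem:balls} with $R=D/(100N)$. Some edge has length at least $D/N$, so $m'\ge1$, and $D>4R$, so there are at least two clusters. Recursively find a tree in each cluster, rooted at its center. Then join these trees using Lemma~\ref{lem:search}.

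By induction, $\Delta(v)\le6\rho(v)\le12R$. So the resulting tree has radius at most $2D+48NR\le3D$. Moreover, $M\le m'+6\cdot32m'=193m'$ and $a_{\max}/\ell_{\min}=O(N^3)$. There are fewer than $2n$ calls, so the running time is polynomial.

An edge is counted in the number $m'$ of a call only if $\ell_e\le D<200N^3\ell_e$. The radius drops by a factor of at least $50N$ at each level, so this happens in at most three calls. The values of $M$ therefore sum to at most $579m$. Let $T$ be the final tree. Every edge $e$ either belongs to the set $E'$ of one call or is discarded. In the latter case its ends are within distance $6D<6\ell_e$ in $T$, and~\eqref{eq:path} gives $\{e\}\preceq6T$. Summing, $G\preceq(64\cdot579+6)\,m\cdot T$. \qed

\section{Constructing Optimal Ultrasparsifiers}\label{sec:ultra}

We now use these trees to prove our main theorem.

\begin{theorem}\label{thm:upper}
For every integer $0\le k\le n$, the graph $G$ has a $(\kappa,k)$-ultrasparsifier with
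$$\kappa=O\left(\min\left\{n,\ \frac nk\log\frac{2n}{k}\right\}\right).$$
It can be found in deterministic polynomial time.
\end{theorem}

The patch theorem needs a trace bound, which is usually obtained from the total stretch of a tree. We will need a trace bound only for the edges between small pieces of $G$. The edges inside the pieces are supported directly by Theorem~\ref{thm:rooted}. The next lemma provides this decomposition.

\begin{lemma}\label{lem:cones}
Let $2\le r\le2m$. In polynomial time, one can find a set $K$ of at most $2m/r$ terminals, a spanning forest $F$ with exactly one terminal in each component, and a partition $E=\Ein\cup\Eout$ such that
$$\Ein\preceq C_0r\cdot F\qquad\text{and}\qquad\sum_{e=uv\in\Eout}w_e\bigl(\dist_F(u,K)+\dist_F(v,K)\bigr)=O(m\log r).$$
\end{lemma}

\begin{proof}
\emph{Terminals.} Let $\rho(v)$ be the least radius with $\vol(\Ball(v,\rho(v)))\ge r$. Scan the vertices in order of nondecreasing $\rho$, and add $v$ to $K$ if $\Ball(v,\rho(v))$ is disjoint from the balls already chosen. Then $|K|\le2m/r$, and $h(v):=\dist_G(v,K)\le2\rho(v)$ for all $v$. Hence
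\begin{equation}\label{eq:small}
\vol\bigl(\{u:\dist_G(u,v)<h(v)/2\}\bigr)<r\qquad\text{for every }v.
\end{equation}
For $v\notin K$, let $p(v)$ be the next vertex on a shortest path from $v$ to $K$. Define the \emph{price} of $e=uv$ to be $c_e=w_e\min\{h(u),h(v)\}$. Edges at terminals have price zero.

\emph{Layers.} Let $t_j=(5/4)^{j+\theta}$ for $j\in\Z$, and let $V_j=\{v:t_j\le h(v)<t_{j+1}\}$. Suppose $0<h(u)\le h(v)$ for an edge $e=uv$. If $\theta$ is uniform in $[0,1)$, then $u$ and $v$ lie in different layers with probability at most $\log_{5/4}(h(v)/h(u))\le5\ell_e/h(u)=5/c_e$. There are at most $n$ distinct layerings. We can thus find $\theta$ for which the edges between layers have total price at most $5m$.

\emph{Cones.} Give the step from $u$ to $v$ along an edge $e$ the cost $\ell_e+h(u)-h(v)\in[0,2\ell_e]$. The step from $p(v)$ to $v$ is free. We partition each layer $V_j$ as follows. Let $Q\subseteq V_j$ be the set of vertices not yet assigned, and let $s\in Q$ minimize $h$. For $0\le\tau\le t_j/4$, let $X(\tau)$ be the set of vertices reachable from $s$ in $G[Q]$ at cost at most $\tau$. The length of a path from $s$ to $v$ is its cost plus $h(v)-h(s)$, and $h(v)-h(s)<t_j/4$. Therefore $G[X(\tau)]$ has radius less than $t_j/2\le h(s)/2$ from $s$. By~\eqref{eq:small}, $\vol(X(\tau))<r$.

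Let $\beta(\tau)$ be the weight of the edges between $X(\tau)$ and $Q\setminus X(\tau)$, and put $\nu(\tau)=1+\frac12\int_0^\tau\beta$. An edge $e$ is counted in $\beta$ on an interval of length at most $2\ell_e$. So $\nu(\tau)\le1+\vol(X(\tau))$, which is at most $r+1$ and at most $2\vol(X(\tau))$. It follows that $\int_0^{t_j/4}\beta/(2\nu)\le\ln(r+1)$, and so some $\tau$ satisfies
$$t_j\,\beta(\tau)\le16\ln(r+1)\vol(X(\tau)).$$
Remove $X(\tau)$ from $Q$, call it a \emph{cone} with apex $s$, and repeat until $Q$ is empty. The edges cut in this step have total price at most $\frac54t_j\beta(\tau)$. Let $\Ein$ consist of the edges inside cones and $\Eout$ of all other edges. We have shown that
\begin{equation}\label{eq:price}
\sum_{e\in\Eout}c_e\le5m+40m\ln(r+1).
\end{equation}

\emph{The forest.} If $s$ is the apex of a cone in $V_j$, then $p(s)\notin V_j$. Indeed, $p(s)$ is not in $Q$ when $s$ is chosen, since $h(p(s))<h(s)$. Nor is it in an earlier cone of $V_j$, since that cone would have contained $s$. Thus $p(s)$ is a terminal or lies in a lower layer.

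Apply Theorem~\ref{thm:rooted} to each cone, rooted at its apex $s$, and attach the resulting tree by the edge from $s$ to $p(s)$. This gives a forest $F$ with one terminal in each component. Each cone has fewer than $r$ edges, so $\Ein\preceq C_0r\cdot F$.

We claim that $\dist_F(v,K)\le h(v)+8t_j$ for $v\in V_j$. Let $s$ be the apex of the cone of $v$. The edge from $s$ to $p(s)$ has length $h(s)-h(p(s))$. By induction over the layers,
$$\dist_F(v,K)\le\tfrac32t_j+h(s)+8t_{j-1}\le h(v)+8t_j .$$
Hence $\dist_F(v,K)\le9h(v)$ for all $v$. Since $w_e(h(u)+h(v))\le1+2c_e$ for $e=uv$, the lemma follows from~\eqref{eq:price}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
By Theorem~\ref{thm:bss}, we may assume that $m=O(n)$. Theorem~\ref{thm:rooted} then gives $\kappa=O(n)$ with no extra edges.

For the second bound, apply Lemma~\ref{lem:cones} and let $W=\Eout/(r\ln(r+1))$. Then
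\begin{equation}\label{eq:FW}
\tfrac12(F+W)\preceq G\preceq O(r\log r)\cdot(F+W).
\end{equation}
We have $\tra(\La_W\La_{F+W}^\dagger)=\sum_iW(x_i)$ for any basis $x_1,\dots,x_{n-1}$ of $\R^V$ modulo constants that is orthonormal for the quadratic form of $F+W$. Choose the basis so that its first $n-|K|$ vectors span the functions that vanish on $K$. Each remaining vector has $W(x_i)\le1$. For vertices $u$ and $v$,
\begin{align*}
\sum_{i\le n-|K|}(x_i(u)-x_i(v))^2&=\max\bigl\{(x(u)-x(v))^2:\ x|_K=0,\ (F+W)(x)\le1\bigr\}\\
&\le\dist_F(u,K)+\dist_F(v,K),
\end{align*}
by~\eqref{eq:path} applied in $F$ with $K$ contracted to one vertex. Summing over the edges of $W$ gives
$$\tra(\La_W\La_{F+W}^\dagger)\le|K|+\frac{O(m\log r)}{r\ln(r+1)}=O(m/r).$$
Theorem~\ref{thm:patch} now yields $\tilde W$ with at most $C_1m/r$ edges, for an absolute constant $C_1$. By~\eqref{eq:FW}, $U=\frac13(F+\tilde W)$ satisfies $U\preceq G\preceq O(r\log r)\cdot U$. For $k\ge C_1/2$, take $r=\max\{2,C_1m/k\}=O(n/k)$. For smaller $k$, the tree suffices.
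\end{proof}

Next we show that this bound cannot be improved for any $k$.

\begin{theorem}\label{thm:lower}
For every $n\ge2$, there is a connected unweighted graph $G$ on $n$ vertices, of maximum degree at most $10$, such that for all $0\le k\le n$, every $(\kappa,k)$-ultrasparsifier of $G$ has
$$\kappa=\Omega\left(\min\left\{n,\ \frac nk\log\frac{2n}{k}\right\}\right).$$
\end{theorem}

We use an expander in which every subgraph with few cycles has long unbranched paths. The \emph{cycle rank} of a graph is its number of edges, minus its number of vertices, plus its number of components. A \emph{thread} is a path whose inner vertices have degree two; its two ends may coincide.

\begin{lemma}\label{lem:hard}
For all large $n$, there is a simple $n$-vertex graph $G$ of maximum degree at most $10$ with $\lambda_2(\La_G)\ge1$ and the following property. For $1\le k\le n$, every nonempty subgraph with minimum degree at least two and cycle rank at most $k$ has a thread with at least $\frac1{24}\ln\frac nk$ edges.
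\end{lemma}

\begin{proof}
Let $G_0$ be the multigraph with edges $\{v,\sigma_i(v)\}$, where $\sigma_1,\dots,\sigma_5$ are independent uniformly random permutations of $V$. By Friedman's theorem~\cite{Fri}, its second adjacency eigenvalue is at most $2\sqrt9+1$ with probability $1-o(1)$. In that case $\lambda_2(\La_{G_0})\ge3$.

The probability that some $s<n$ vertices span at least $s+t$ edges is at most
$$\binom ns2^{5s}(s/n)^{s+t}\le(32e)^s(s/n)^t .$$
For $t=\lceil7s/\ln(n/s)\rceil$, these bounds sum over $s$ to less than $\frac1{10}$. So we can fix $G_0$ with $\lambda_2(\La_{G_0})\ge3$ in which $t\ln(n/s)\le7s$ whenever $s$ vertices span at least $s+t$ edges, $t\ge1$. Adding the inequality $t\ln(s/t)\le s$, we get
\begin{equation}\label{eq:sparse}
s\ge\tfrac18\,t\ln(n/t).
\end{equation}
By the case $t=1$, the cycles with fewer than $\frac1{16}\ln n$ edges, including loops and pairs of parallel edges, are vertex-disjoint. Delete one edge from each of them to obtain $G$. Apart from loops, the deleted edges form a matching, so $\lambda_2$ drops by at most $2$.

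Consider a component of a subgraph as in the statement, and let $j\le k$ be its cycle rank. If $j=1$, it is a cycle with at least $\frac1{16}\ln n$ edges. If $j\ge2$, it has at least $\frac18(j-1)\ln(n/k)$ edges by~\eqref{eq:sparse}. Suppressing its vertices of degree two leaves at most $3(j-1)$ edges, so one of its threads is long enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
The case $k=0$ follows from the case $k=1$. Since $\kappa\ge1$, we may assume that $n/k$ exceeds a large constant. Take $G$ from Lemma~\ref{lem:hard}, and let $\Lambda$ be the largest integer with $2\Lambda+1\le\frac1{24}\ln\frac nk$. Let $U$ be a $(\kappa,k)$-ultrasparsifier. It is connected, so its cycle rank is at most $k$. Its weights are at most $10$, because $U(\one_v)\le G(\one_v)\le10$. We will construct test functions that vary slowly along the threads of $U$.

\emph{Peeling.} Delete the vertices of $U$ in steps. If there is a vertex of degree at most one, delete it, and call its neighbor (if any) its parent. Otherwise, choose a thread $v_0,\dots,v_{2\Lambda+1}$ of the current graph and delete its inner vertices. The parent of $v_i$ is $v_{i-1}$ for $1\le i\le\Lambda$, and $v_{i+1}$ for $\Lambda<i\le2\Lambda$. The parent relation defines a rooted forest $T$. It contains all edges of $U$ except the middle edges $v_\Lambda v_{\Lambda+1}$ of the chosen threads.

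At most $2k$ threads are chosen. To see this, let $j$ be the current cycle rank and $\gamma\le j$ the number of components that contain a cycle. Deleting a vertex of degree at most one changes neither. If the middle edge of a chosen thread lies on a cycle, then $j$ drops by one and $\gamma$ drops by at most one. If it is a bridge, then both of its sides contain cycles, so $\gamma$ grows by one. In both cases the nonnegative quantity $2j-\gamma$ decreases.

\emph{Pieces.} Repeatedly split off a minimal rooted subtree of $T$ with more than $n/50$ vertices. Each has at most $1+n/5\le n/4$ vertices. This cuts at most $50$ edges and divides $T$ into pieces of size at most $n/4$. Call a chosen thread \emph{intact} if none of its edges is cut.

\emph{Test functions.} We assign a unit vector $f(v)$ to each vertex, in the reverse order of deletion, and parents first. The top vertex of each piece receives a new coordinate vector. Each intact thread receives a new coordinate vector $g$, and for $1\le i\le\Lambda$ we set
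$$f(v_i)=\cos\tfrac{\pi i}{2\Lambda}\,f(v_0)+\sin\tfrac{\pi i}{2\Lambda}\,g,\qquad
f(v_{2\Lambda+1-i})=\cos\tfrac{\pi i}{2\Lambda}\,f(v_{2\Lambda+1})+\sin\tfrac{\pi i}{2\Lambda}\,g .$$
Every other vertex copies the vector of its parent.

Consider the sum of $\|f(u)-f(v)\|^2$ over the edges $uv$ of $U$. Both ends of the middle edge of an intact thread receive $g$, so the thread contributes at most $2\Lambda(\frac{\pi}{2\Lambda})^2$. The cut edges and the middle edges of the other chosen threads number at most $100$, and each contributes at most $4$. All remaining edges contribute zero. Thus the coordinates $f_1,f_2,\dots$ of $f$ satisfy
$$\sum_aU(f_a)\le10\,(400+\pi^2k/\Lambda).$$
On the other hand, each $f_a$ is supported on at most two pieces, and so on at most $n/2$ vertices. Its projection orthogonal to the constants thus has squared norm at least $\frac12\|f_a\|^2$. Since $\lambda_2(\La_G)\ge1$, we get $\sum_aG(f_a)\ge\frac12\sum_a\|f_a\|^2=n/2$. Therefore
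$$\kappa\ge\frac{n}{20\,(400+\pi^2k/\Lambda)},$$
and the theorem follows because $\Lambda=\Omega(\log(2n/k))$.
\end{proof}

\section{Ultrasparsifiers with New Edges}\label{sec:free}

The lower bound above uses the fact that $U$ is a subgraph of $G$. In this section, we drop that requirement and again find the optimal bound.

\begin{theorem}\label{thm:free}
For every integer $0\le k\le n$, there is a weighted graph $U$ on $V$ with at most $n-1+k$ edges such that $U\preceq G\preceq O(\frac n{k+1})\cdot U$. For the complete graph, this is optimal up to a constant factor.
\end{theorem}

Theorem~\ref{thm:forest} gives a forest that approximates $G$ on a subspace of small codimension. We first show that this subspace can be taken to consist of the functions that vanish on a few vertices.

\begin{lemma}\label{lem:ground}
Let $1\le k<n$ and $r=m/k$. There are a spanning forest $F$ of $G$ and a set $K$ of at most $3(k-1)$ vertices such that $G(x)\le9rF(x)$ whenever $x$ vanishes on $K$.
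\end{lemma}

\begin{proof}
Take $F$ from Theorem~\ref{thm:forest}. Let $Z$ be the space of functions that are constant on the components of $F$, and let $Y=\{x:x^T\La_G\zeta=0\text{ for all }\zeta\in Z\}$. Then $Y$ has codimension at most $k-1$ and $Y+Z=\R^V$. The eigenvalue bound says that $G(x)\le rF(x)$ on $Y$.

Let $\Ein$ consist of the edges of $G$ inside components of $F$, and $\Eout$ of the others. Adding a function in $Z$ changes neither $\Ein(x)$ nor $F(x)$, so $\Ein\preceq rF$. Define $D(x)=\sum_{e=uv\in\Eout}w_e(x(u)^2+x(v)^2)$. Then $\Eout(x)\le2D(x)$ for all $x$, and $\Eout(x)=D(x)$ if $x$ is supported in one component of $F$.

Root the trees of $F$ and visit the vertices, children first, starting with $K=\emptyset$. At $v$, let $S_v$ consist of $v$ and those descendants whose path to $v$ avoids $K$. If some $g_v$ supported on $S_v$ has $D(g_v)>4rF(g_v)$, add $v$ to $K$ and scale $g_v$ so that $D(g_v)=1$. At the end, each component of $F-K$ equals $S_v$ for some $v\notin K$. If $x$ vanishes on $K$, then both $D(x)$ and $F(x)$ split as sums over these components. Hence $D(x)\le4rF(x)$, and $G(x)\le9rF(x)$.

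It remains to bound $|K|$. The functions $g_v$, $v\in K$, have disjoint supports, so each edge meets at most two of the supports. For $x=\sum_{v\in K}c_vg_v$ with $c\ne0$, this gives
$$D(x)=\|c\|^2,\qquad F(x)\le2\sum_{v\in K}c_v^2F(g_v)<\frac{\|c\|^2}{2r}.$$
As a quadratic form in $c$, $\Eout(x)$ has trace $|K|$ and eigenvalues at most $2$. At least $|K|/3$ of its eigenvalues are therefore at least $\frac12$. On the span of their eigenvectors, $G(x)\ge\|c\|^2/2>rF(x)$ for $c\neq0$. This span meets $Y$ trivially, so $|K|/3\le k-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
By Theorem~\ref{thm:bss}, assume that $m=O(n)$. For bounded $k$, use the tree of Theorem~\ref{thm:forest}. Otherwise, apply Lemma~\ref{lem:ground} with parameter $k'=\lfloor k/C\rfloor$, where $C$ is a large constant, so that $r=O(n/k)$. Add a vertex to $K$ if it is empty.

Given $x$, let $\bar x$ minimize $G(\cdot)$ among the functions that agree with $x$ on $K$. Then $G(\bar x)=S(x)$, where $S$ is the weighted graph on $K$ whose Laplacian is the Schur complement of $\La_G$. Moreover, $G(x)=S(x)+G(x-\bar x)$. Since $x-\bar x$ vanishes on $K$,
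$$G(x-\bar x)\le9rF(x-\bar x)\le18r\bigl(F(x)+F(\bar x)\bigr)\le18r\bigl(F(x)+S(x)\bigr).$$
Thus $\frac12(F+S)\preceq G\preceq(18r+1)(F+S)$. By Theorem~\ref{thm:bss}, we can replace $S$ by a graph $S'$ with $O(k')\le k$ edges, and $U=\frac12(F+S')$ is the required graph.

For the lower bound, let $G$ be the complete graph, and suppose that $U$ has at most $n-1+k$ edges and $U\preceq G\preceq\kappa U$. Then $U$ is connected, and its weighted degrees are less than $n$. Take a spanning tree of $U$ and a vertex $c$ whose removal leaves subtrees of size at most $n/2$. Some union $A$ of these subtrees has $n/4\le|A|\le n/2$. Every edge of $U$ that leaves $A$ is incident to $c$ or is one of at most $k$ non-tree edges. Hence $U(\one_A)\le(k+1)n$, whereas $G(\one_A)\ge3n^2/16$. We conclude that $\kappa\ge3n/(16(k+1))$.
\end{proof}

\begin{thebibliography}{KMST10}

\bibitem[ABN08]{ABN08} I.~Abraham, Y.~Bartal, and O.~Neiman. Nearly tight low stretch spanning trees. In \emph{FOCS}, 2008.

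\bibitem[AKPW95]{AKPW} N.~Alon, R.~M. Karp, D.~Peleg, and D.~West. A graph-theoretic game and its application to the $k$-server problem. \emph{SIAM J. Comput.}, 24, 1995.

\bibitem[AN19]{AN} I.~Abraham and O.~Neiman. Using petal-decompositions to build a low stretch spanning tree. \emph{SIAM J. Comput.}, 48, 2019.

\bibitem[BH01]{BH} E.~Boman and B.~Hendrickson. On spanning tree preconditioners. Manuscript, Sandia National Laboratories, 2001.

\bibitem[BSS12]{BSS} J.~Batson, D.~A. Spielman, and N.~Srivastava. Twice-Ramanujan sparsifiers. \emph{SIAM J. Comput.}, 41, 2012.

\bibitem[CNW16]{CNW} M.~B. Cohen, J.~Nelson, and D.~P. Woodruff. Optimal approximate matrix product in terms of stable rank. In \emph{ICALP}, 2016. arXiv:1507.02268.

\bibitem[EEST08]{EEST} M.~Elkin, Y.~Emek, D.~A. Spielman, and S.-H. Teng. Lower-stretch spanning trees. \emph{SIAM J. Comput.}, 38, 2008.

\bibitem[Fri08]{Fri} J.~Friedman. A proof of Alon's second eigenvalue conjecture and related problems. \emph{Mem. Amer. Math. Soc.}, 195, 2008.

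\bibitem[GTZ97]{GTZ} S.~A. Goreinov, E.~E. Tyrtyshnikov, and N.~L. Zamarashkin. A theory of pseudoskeleton approximations. \emph{Linear Algebra Appl.}, 261, 1997.

\bibitem[Haj26]{Haj} M.~Hajiaghayi. Logarithmic embeddings into probabilistic spanning trees for distances and capacities. arXiv:2611.05189, 2026.

\bibitem[JS21]{JS} A.~Jambulapati and A.~Sidford. Ultrasparse ultrasparsifiers and faster Laplacian system solvers. In \emph{SODA}, 2021. arXiv:2011.08806.

\bibitem[KMST10]{KMST} A.~Kolla, Y.~Makarychev, A.~Saberi, and S.-H. Teng. Subgraph sparsification and nearly optimal ultrasparsifiers. In \emph{STOC}, 2010. Statement numbers refer to arXiv:0912.1623.

\bibitem[LR99]{LR} T.~Leighton and S.~Rao. Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. \emph{J. ACM}, 46, 1999.

\bibitem[Nes25]{Nes} Y.~Nesterenko. About subspaces the most deviating from the coordinate ones. arXiv:2511.02387, 2025.

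\bibitem[SP26]{SP} R.~Sengupta and M.~Pautov. On the submatrices with the best-bounded inverses. arXiv:2604.05944, 2026.

\bibitem[SS12]{SS} D.~A. Spielman and N.~Srivastava. An elementary proof of the restricted invertibility theorem. \emph{Israel J. Math.}, 190, 2012.

\bibitem[ST04]{ST04} D.~A. Spielman and S.-H. Teng. Nearly-linear time algorithms for graph partitioning, graph sparsification, and solving linear systems. In \emph{STOC}, 2004.

\bibitem[Zha10]{Zhang} C.-H. Zhang. Nearly unbiased variable selection under minimax concave penalty. \emph{Ann. Statist.}, 38, 2010.

\end{thebibliography}

\end{document}
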